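\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\it Proof. }}{\hfill$\Box$\vspace{2ex}}
\def\longbox#1{\parbox{0.85\textwidth}{#1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Maximum Weight Stable Set in ($S_{t,t,t}$, bull)-free graphs and in $S_{t,t,t}$-free graphs of bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be any graph whose components are paths or subdivided claws. We show that a maximum weight stable set of an ($F$, bull)-free graph can be found in polynomial time; for every other $F$ the problem is NP-hard. More generally, we solve the problem in time $n^{O(d+1)}$ in $F$-free graphs of VC-dimension $d$. This gives polynomial time in $F$-free graphs of bounded clique number, and time $n^{O(\log n)}$ in all $F$-free graphs.
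\end{abstract}

\section{Introduction}

A set of vertices of a graph is \emph{stable} if it spans no edge. In the \emph{Maximum Weight Stable Set problem} (MWSS) every vertex has a nonnegative integer weight, and one asks for a stable set of largest total weight.

A graph is \emph{$F$-free} if $F$ is not one of its induced subgraphs, and \emph{$(F,F')$-free} if it is both $F$-free and $F'$-free. We write $P_t$, $C_t$, $K_t$ for the path, cycle and complete graph with $t$ vertices, and $S_{i,j,k}$ for the tree formed by three paths of lengths $i,j,k$ with a common end. The \emph{bull} is a triangle with pendant edges at two of its vertices. As in \cite{MP}, a graph is called \emph{special} if each of its components is a path or some $S_{i,j,k}$. The following is known about MWSS in $F$-free graphs.

\begin{itemize}\itemsep0pt
\item It is NP-hard in every class defined by finitely many forbidden induced subgraphs, none of them special (Alekseev \cite{A}).
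\item It is conjectured to be polynomial for every special $F$. This is known for $S_{1,1,2}$ \cite{LM} and for $P_6$ \cite{GKPP}, but is open for $P_7$.
\item It can be solved in quasi-polynomial time if $F$ is a path \cite{GL}, in fact in time $n^{O(\log^2 n)}$ \cite{PPR}. The same holds for every special $F$, with a higher power of $\log n$ \cite{GLMPPR}.
\item It is polynomial for every special $F$ if a biclique is also excluded, as a subgraph \cite{ACDPR} or only as an induced subgraph \cite{CR}.
\end{itemize}

Less is known when large induced bicliques are allowed. Brandst\"adt and Mosca \cite{BM} gave a polynomial algorithm for $(P_7,K_3)$-free graphs, and Chudnovsky et al.\ \cite{CCKPR} for $(P_7,K_r)$-free graphs. Maffray and Pastor \cite{MP} gave one for ($P_7$, bull)-free graphs and one for ($S_{1,2,3}$, bull)-free graphs, and asked about $P_8$ and $S_{2,2,2}$. We settle the bull-free problem for all $F$.

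\begin{theorem}\label{thm:bull}
For every special graph $F$, there is a polynomial time algorithm for MWSS in ($F$, bull)-free graphs.
\end{theorem}

The bull is not special, so by Alekseev's theorem no other $F$ has this property, unless P${}={}$NP.

The \emph{VC-dimension} of a graph is the largest size of a set $Z$ of vertices such that every subset of $Z$ is the intersection of $Z$ with the neighborhood of a vertex. We derive Theorem~\ref{thm:bull} from the following result. (Running times omit a factor polynomial in the length of the weights.)

\begin{theorem}\label{thm:vc}
For every special graph $F$ there is a constant $c$ such that MWSS can be solved in time $O(n^{c(d+1)})$ in $F$-free graphs with $n$ vertices and VC-dimension $d$.
\end{theorem}

\begin{corollary}\label{cor}
For every special graph $F$ and every integer $r$, MWSS can be solved in polynomial time in $(F,K_r)$-free graphs, and in time $n^{O(\log n)}$ in $F$-free graphs.
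\end{corollary}

The first part extends the results on MWSS in \cite{ACDPR,BM,CCKPR}, and the second improves the bounds in \cite{GL,GLMPPR,PPR}. We do not prove the conjecture itself.

Section~\ref{sec:str} contains the structural lemmas. The algorithm for $S_{t,t,t}$-free graphs is in Section~\ref{sec:alg}, and the results above are deduced in Section~\ref{sec:bull}.

\medskip

Throughout, $G$ is a graph with vertex set $V$, and $n=|V|\ge2$. We write $N(v)$ for the set of neighbors of $v$, and put $N[v]=N(v)\cup\{v\}$ and $N[D]=\bigcup_{v\in D}N[v]$. A set $D$ is \emph{connected} if $G[D]$ is, and components are treated as vertex sets. Two sets \emph{touch} if they intersect or some edge has an end in each. If one of them is connected and has at least two vertices, then touching implies that such an edge exists.

\medskip

The algorithm is a dynamic program over the components of graphs $G\sm X$, where $X$ ranges over $n^{O(d+1)}$ sets. We describe these sets by measures on $V$. If the algorithm fails, then a robber escapes from cops who use measures of bounded mass, in a variant of the game of Seymour and Thomas \cite{ST}. The main step (Lemma~\ref{lem:esc}) shows that a robber who escapes from mass $M$ also escapes from mass $4M$, whereas no robber escapes from mass $n$.

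Several ingredients come from earlier work. Extended strip decompositions are due to Chudnovsky and Seymour \cite{CS}, and their use for MWSS to \cite{CPPT}. Vertices with heavy neighborhoods are central in \cite{CPPT,GL,PPR}. Bousquet, Lagoutte and Thomass\'e \cite{BLT} combined duality with VC-dimension to separate cliques from stable sets. Lemma~\ref{lem:pack} is an analogue of a lemma of Hajebi and Spirkl \cite{HS} for graphs with no large induced biclique. Its three uses below (for long paths, interfaces and copies of $S_{t,t,t}$) have counterparts in \cite{CR}.

\section{Structural description}\label{sec:str}

Fix an integer $t\ge2$. An \emph{extended strip decomposition} of $G$, or simply a \emph{decomposition}, consists of:
\begin{itemize}\itemsep0pt
\item a graph $H$, whose vertices are called \emph{nodes};
\item a partition of $V$ into possibly empty \emph{atoms} $\eta(o)$, one for each node, edge and triangle $o$ of $H$; the atoms of edges are called \emph{strips};
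\item for each edge $xy$ of $H$, two subsets $\eta(xy,x)$ and $\eta(xy,y)$ of $\eta(xy)$, called its \emph{interfaces} at $x$ and at $y$.
\end{itemize}
All edges must be present between different interfaces at the same node. Every other edge between different atoms must join some $\eta(x)$ to an interface at $x$, or some $\eta(xyz)$ to $\eta(xy,x)\cap\eta(xy,y)$.

The \emph{particles} are the sets $\eta(x)$ for isolated nodes $x$, and the sets $\eta(x)\cup\eta(y)\cup\eta(xy)\cup\bigcup_z\eta(xyz)$ for edges $xy$. (The other kinds of particles in the literature are subsets of these.) Intersecting all sets with $D\subseteq V$ gives the \emph{restriction} of the decomposition to $G[D]$.

\begin{theorem}[\cite{BMNP}]\label{thm:BMNP}
Let $G$ be $S_{t,t,t}$-free, with nonnegative vertex weights $\nu$. There are a set $S$ of at most $3t+11$ vertices and a decomposition of $G\sm N[S]$ such that every particle $P$ satisfies $\nu(P)\le\nu(V)/2$, and $N[P]\subseteq P\cup N[S_P]$ for some set $S_P\supseteq S$ of at most $3t+13$ vertices. For integer weights they can be found in polynomial time.
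\end{theorem}

The decomposition in \cite{BMNP} has no empty interface, and $S_P$ is obtained by adding to $S$ a vertex from each interface in $P$. Real weights follow from rational ones by taking a limit.

The next lemma is the matching argument of \cite{CPPT}, in the form that we need.

\begin{lemma}\label{lem:match}
Given $G$ with weights $w$, a decomposition of $G$ and a nonempty list $\cJ$ of stable sets, one can find in polynomial time a stable set that is at least as heavy as every stable set $I$ with the following property: for each particle $P$, some $J\in\cJ$ has $J\cap P=I\cap P$.
\end{lemma}
\begin{proof}
Let each node select at most one incident edge. For each edge $xy$, form a set from $\eta(xy)$ by deleting the interface at each end that does not select $xy$, adding the atom of each end that does, and adding all atoms $\eta(xyz)$ if both ends do. These sets and the unused atoms of nodes and triangles pairwise do not touch, and each lies in a particle. Taking in each of them the heaviest trace of a member of $\cJ$ gives a stable set. It is at least as heavy as $I$ when each node $x$ selects the edge, if there is one, whose interface at $x$ meets $I$.

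The weight of this stable set is a constant plus one term for each selected edge, and that term depends only on the edge and on which ends select it. For each edge $e=xy$, add to $H$ a vertex $v_e$ adjacent to $x$ and $y$. Let $xv_e$, $yv_e$ and $xy$ stand for the selection of $e$ by $x$ only, by $y$ only and by both. Selections correspond to matchings, so a maximum weight matching gives the best one.
\end{proof}

A node is \emph{active} in a set $D$ if $D$ meets two different interfaces at it. A \emph{rung} of an edge $xy$ is a path of $G[\eta(xy)]$ from $\eta(xy,x)$ to $\eta(xy,y)$, possibly with one vertex. Let $H^\circ$ be the spanning subgraph of $H$ formed by the edges that have a rung.

\begin{lemma}\label{lem:conn}
Let $D$ be a connected set.
\begin{itemize}\itemsep0pt
\item[(a)] If $D$ meets $\eta(xy)$ and neither $x$ nor $y$ is active in $D$, then no node is.
\item[(b)] If no node is active in $D$, then $D$ lies in a particle.
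\item[(c)] If some node is active in $D$, then the active nodes induce a connected subgraph of $H^\circ$.
\end{itemize}
\end{lemma}
\begin{proof}
Take a path of $G[D]$ and list in order its vertices that lie in strips. Two successive ones are adjacent, or are separated by vertices of a single atom of a node or triangle. In both cases, either they lie in different interfaces at one node, which is then active, or they lie in the same strip and are adjacent or share an interface.

So in (a) and (b) the set $D$ meets at most one strip. This proves (a). In (b), if $D$ meets $\eta(xy)$, then every other atom met by $D$ touches $\eta(xy)$, and $D$ lies in the particle of $xy$. If $D$ meets no strip, it lies in one atom.

For (c), take a path between interfaces at two given active nodes, and cut its list into maximal runs within one strip. Each run leads from an interface at an active node to an interface at an active node, at which the next run starts. If these two nodes differ, then a minimal part of the run that joins the two interfaces is a rung.
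\end{proof}

From now on \emph{$I$ is a fixed maximal stable set of $G$}. A \emph{measure} is a function $\mu:V\to\mathbb{R}_{\ge0}$. We write $\mu(Z)=\sum_{v\in Z}\mu(v)$ and call $|\mu|=\mu(V)$ the \emph{mass} of $\mu$. Inequalities, maxima and minima of measures are pointwise, and $\one_Z$ is the indicator of $Z$. Put
\[
X(\mu)=\{v\in V\mid \mu(N(v))\ge1\},\qquad
\lambda(\mu)=\max_{v\in I}\mu(N(v)).
\]
If $\lambda(\mu)<1$, then $X(\mu)$ is disjoint from $I$. Put also $e(\mu,\mu')=\sum_v\mu(v)\mu'(N(v))$, which is symmetric, and $e(\mu)=e(\mu,\mu)$. If two independent random sets contain each $v$ with probability at most $\mu(v)$ and $\mu'(v)$ respectively, then an edge joins them with probability at most $e(\mu,\mu')$.

For $q\ge1$, an \emph{$(a,q)$-patch in $U$} is a measure $\tau$ supported in $U\cup I$ with
\[
\tau(V\sm I)\le a,\qquad |\tau|\le aq,\qquad \lambda(\tau)\le a/q.
\]
The sum of an $(a,q)$-patch and an $(a',q)$-patch is an $(a+a',q)$-patch.

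\begin{lemma}\label{lem:hit}
Let $0<\delta\le1\le q$. Consider a family of measures of mass at most $1$, supported in $U$, all of whose convex combinations $\mu$ satisfy $e(\mu)\ge\delta$. Then there is a $(4/\delta,q)$-patch $\tau$ in $U$ such that $X(\tau)$ meets the support of every member.
\end{lemma}
\begin{proof}
Let $\alpha_0=0$. Given $\alpha_j$, let $\mathcal M_j$ consist of the members whose support avoids $X(\alpha_j)$. If some convex combination $\mu$ of $\mathcal M_j$ has $\lambda(\mu)\le1/q$, put $\alpha_{j+1}=\alpha_j+\mu$. Here $e(\mu,\alpha_j)\le1$ and $e(\mu)\le1$, so by induction $e(\alpha_j)\le3j$. As $e(\alpha_j)\ge\delta j^2$, the process stops at some $j\le3/\delta$.

If $\mathcal M_j$ is then empty, take $\tau=\alpha_j$. Otherwise the convex hull of the vectors $(\mu(N(v)))_{v\in I}$, $\mu\in\mathcal M_j$, is disjoint from $(-\infty,1/q)^I$. A separating hyperplane gives a probability measure $\pi$ on $I$ with $e(\pi,\mu)\ge1/q$ for all $\mu\in\mathcal M_j$. So the support of each such $\mu$ has a vertex $v$ with $\pi(N(v))\ge1/q$. Since $I$ is stable, $\lambda(\pi)=0$, and we take $\tau=\alpha_j+q\pi$.
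\end{proof}

\begin{lemma}\label{lem:pack}
Consider a family of connected subsets of $U$, each of size $r\ge2$, such that among any $\ell\ge2$ members some two touch. For every $q\ge1$ there is a $(4\ell^2r^2,q)$-patch $\tau$ in $U$ such that $X(\tau)$ meets every member.
\end{lemma}
\begin{proof}
A convex combination $\mu$ of the measures $\one_Q/r$, with $Q$ in the family, is the mean of $\one_Q/r$ for a random member $Q$. Among $\ell$ independent copies of $Q$, two are joined by an edge. So $\ell^2r^2e(\mu)\ge1$, and Lemma~\ref{lem:hit} applies.
\end{proof}

Consider a decomposition of an induced subgraph $G[K]$. For a set $Y$ of nodes, let $W(Y)$ be the union of the atoms of the nodes of $Y$, the interfaces at these nodes, and the atoms of the edges and triangles with at least two nodes in $Y$. Every particle lies in some $W(Y)$ with $|Y|\le2$. For $v\in K$, we have $N[v]\cap K\subseteq W(Y)$, where $Y$ consists of the at most three nodes that index the atom of $v$.

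A set $X\subseteq V$ \emph{cleans} a node $x$ if $K\sm X$ meets at most one interface at $x$. It \emph{seals} $x$ if it cleans $x$ and every $y$ such that $K\sm X$ meets $\eta(xy,x)$. Both properties pass to supersets of $X$.

\begin{lemma}\label{lem:seal}
For every node $x$ and every $q\ge1$ there is a $(128,q)$-patch $\tau$ in $K$ such that $X(\tau)$ seals $x$. If $X$ seals all nodes of $Y$, then a connected set $D\subseteq K\sm X$ that meets $W(Y)$ has no active node, and so lies in a particle.
\end{lemma}
\begin{proof}
The edges of $G$ between different interfaces at $x$ pairwise touch, so Lemma~\ref{lem:pack} gives a $(64,q)$-patch that cleans $x$. After that, at most one node $y$ has to be cleaned.

For the second statement we may assume that $D$ meets a strip. A shortest path of $G[D]$ from $W(Y)$ to a strip ends in the strip of an edge within $Y$, or in an interface at a node of $Y$. In both cases $X$ cleans both ends of the corresponding edge, and Lemma~\ref{lem:conn} applies.
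\end{proof}

The set $N[S]$ in Theorem~\ref{thm:BMNP} may meet $I$. We now replace it by a patch. It is essential that $\varepsilon$ and $a$ below do not depend on $q$.

\begin{lemma}\label{lem:sep}
There are $\varepsilon>0$ and $a\ge1$, depending only on $t$, with the following property. Let $G$ be $S_{t,t,t}$-free, let $U\subseteq V$ and $q\ge1$, and let $\nu$ be a probability measure with $\nu(N[v])\le\varepsilon$ for all $v\in U\cup\supp\nu$. Then there is an $(a,q)$-patch $\tau$ in $U$ such that, for every connected $D\subseteq U\sm X(\tau)$, the graph $G[D]$ has a decomposition whose particles $P$ all satisfy $\nu(N[P])\le2/3$.
\end{lemma}
\begin{proof}
All neighborhoods are taken in $G$. Let $V_0=U\cup\supp\nu$, and put
\[
p=200^{-3(t+2)},\qquad \delta=\frac{p}{8t^2(3t+4)^2},\qquad \varepsilon=\frac{\delta}{60}.
\]
Note that $e(\nu,\mu)\le\varepsilon|\mu|$ whenever $\mu$ is supported in $V_0$.

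A \emph{fan} at $v\in V_0$ consists of a set $B\subseteq\supp\nu$ with $\nu(B)\ge1/10$ and, for each $b\in B$, a path from $v$ to $b$ that has between $3$ and $t+1$ vertices and whose interior $Q_b$ lies in $U$. The fan \emph{reaches} the vertices of $B$. Its \emph{measure} is $\frac1t\sum_{b\in B}\nu(b)\one_{Q_b}$, which has mass at most $1$. A \emph{hub} is a pair $(v,\varphi)$, where $\varphi$ is a convex combination of measures of fans at $v$ and $e(\varphi)<\delta$. Our first claim is:
\begin{equation}\label{hub}
\longbox{Let $(v,\varphi)$ be a random hub taking finitely many values, let $\xi$ be the law of $v$, and let $\bar\varphi$ be the mean of $\varphi$. Then $e(\xi+\bar\varphi)\ge\delta$.}
\end{equation}
Proof: Suppose not. Then $\psi=\xi+\bar\varphi+\nu$ satisfies $e(\psi)<\delta+5\varepsilon<2\delta$. Similarly $e(\varphi+\nu)<2\delta$ for every hub. A \emph{random fan} is obtained by drawing a hub, and then a fan according to the coefficients of its convex combination.

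Draw a hub $(v_0,\varphi_0)$, and then three fans $\Phi_{1,0},\Phi_{2,0},\Phi_{3,0}$ independently according to the coefficients of $\varphi_0$. Independently of these and of each other, draw for $i=1,2,3$ random fans $\Phi_{i,1},\ldots,\Phi_{i,t}$ and vertices $b_{i,0},\ldots,b_{i,t}$ with law $\nu$. Call $i$ \emph{successful} if $\Phi_{i,0}$ reaches $b_{i,0}$, and $\Phi_{i,j}$ reaches $b_{i,j-1}$ and $b_{i,j}$ for $1\le j\le t$.

Let $f(b,b')$ be the probability that a random fan reaches both $b$ and $b'$. Then $\sum_{b,b'}\nu(b)\nu(b')f(b,b')\ge1/100$. Repeatedly discard a vertex $b$ of $\supp\nu$ for which $\sum\nu(b')f(b,b')<1/200$, the sum being over the remaining $b'$. This lowers the double sum by less than $\nu(b)/100$, so a nonempty set remains, and it has measure at least $1/200$. By considering sequences of $t+2$ vertices in that set, we see that a given $i$ is successful with probability at least $200^{-(t+2)}$. Given $(v_0,\varphi_0)$, the three events are independent and equally likely. By Jensen's inequality they all occur with probability at least $p$.

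Let $L_{i,0}$ be the path of $\Phi_{i,0}$ to $b_{i,0}$, with $v_0$ removed. For $j\ge1$, let $L_{i,j}$ be the union of the paths of $\Phi_{i,j}$ to $b_{i,j-1}$ and $b_{i,j}$. A path that does not exist counts as empty. Each of the sets $L_{i,j}$ and $\{v_0\}$ contains a given vertex $u$ with probability at most $2t\psi(u)$. Consider the pairs $L_{i,j},L_{i',j'}$ with $i\ne i'$ or $|j-j'|\ge2$, and the pairs $\{v_0\},L_{i,j}$ with $j\ge1$. Except for the pairs $L_{i,0},L_{i',0}$, the two sets are independent, so an edge joins them with probability less than $8t^2\delta$. The bound also holds for $L_{i,0},L_{i',0}$: given $(v_0,\varphi_0)$, they are independent and contain $u$ with probability at most $t(\varphi_0+\nu)(u)$.

There are fewer than $(3t+4)^2$ pairs. Hence in some outcome all $i$ are successful and none of these pairs touch. For each $i$, take a shortest path from $v_0$ to $L_{i,t}$ in the connected set $\{v_0\}\cup L_{i,0}\cup\cdots\cup L_{i,t}$. It has more than $t$ edges, and the three paths, with $v_0$ removed, do not touch. So $G$ contains an induced $S_{t,t,t}$. This contradiction proves \eqref{hub}.

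\medskip

We apply Lemma~\ref{lem:hit} to two families. The first consists of the measures $(\one_{\{v\}}+\varphi)/2$ for the hubs with $v\in U$. By \eqref{hub}, its convex combinations have $e\ge\delta/4$. The second consists of the means $\bar\varphi$ of the random hubs with $\xi\le10\nu$. It is convex, and \eqref{hub} gives $e(\bar\varphi)\ge\delta-30\varepsilon=\delta/2$. Let $\tau_1$ be the sum of the two patches, and let $U_1=U\sm X(\tau_1)$.

Let $T$ be the set of all $v\in V_0$ for which there is a hub $(v,\varphi)$ with $\supp\varphi\subseteq U_1$. The first family shows that $T\cap U_1=\emptyset$. The second shows that $\nu(T)<1/10$, since otherwise we could draw $v$ from $\nu$ conditioned on $T$.

Apply Theorem~\ref{thm:BMNP} to $G[V_0\sm T]$ and $\nu$, obtaining $S$ and a decomposition. For each $s\in S$ we take two more patches in $U$.
\begin{itemize}\itemsep0pt
\item Since $s\notin T$, Lemma~\ref{lem:hit} applies, with $\delta$, to those measures of fans at $s$ that are supported in $U_1$.
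\item Since $G$ is $S_{t,t,t}$-free, Lemma~\ref{lem:pack} applies, with $\ell=3$, to the sets $\{u_1,\ldots,u_t\}\subseteq U$ such that $s$-$u_1$-$\cdots$-$u_t$ is an induced path.
\end{itemize}
Let $\tau$ be the sum of $\tau_1$ and all these patches. It is an $(a,q)$-patch in $U$, where $a$ depends only on $t$.

Let $D\subseteq U\sm X(\tau)$ be connected; thus $D\subseteq U_1\subseteq V_0\sm T$. If $D$ avoids $N[S]$, restrict the decomposition to $D$. For each particle $P$,
\[
\nu(N[P\cap D])\le\nu(P)+\nu(N[S_P])+\nu(T)\le\tfrac12+(3t+13)\varepsilon+\tfrac1{10}\le\tfrac23.
\]
Now let $D$ meet $N[s]$, where $s\in S$. By the second patch for $s$, every shortest path from $s$ in $G[D\cup\{s\}]$ has at most $t$ vertices. So each vertex of $N[D]\sm N[s]$ is joined to $s$ by a path with between $3$ and $t+1$ vertices and interior in $D$. By the first patch for $s$, these paths contain no fan. Hence $\nu(N[D])<1/10+\varepsilon$, and the decomposition with a single node will do.
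\end{proof}

The VC-dimension is used only in the next lemma.

\begin{lemma}\label{lem:sample}
Fix $M\ge1$. If $G$ has VC-dimension $d$, then one can construct in time $n^{O(d+1)}$, without knowing $I$, a family $\cX$ of subsets of $V$ with this property: for every measure $\mu$ with $|\mu|\le M$ and $\lambda(\mu)\le1/4$, some $X\in\cX$ satisfies $X(\mu)\subseteq X\subseteq V\sm I$.
\end{lemma}
\begin{proof}
Compute $d$ by exhaustive search. By the approximation theorem for set systems of VC-dimension $d$ \cite{VC,LLS}, there is $s_0=O(M^2(d+1))$ such that every probability measure $\nu$ has a sample $z_1,\ldots,z_s$, with $s\le s_0$ and repetitions allowed, in which the proportion of terms in $N(v)$ is within $1/(4M)$ of $\nu(N(v))$ for all $v$. For each sequence of $s\le s_0$ vertices and each $h\in\{1,\ldots,s+1\}$, put into $\cX$ the set of vertices adjacent to at least $h$ terms.

Let $m=|\mu|$. If $m<1$, take $X=\emptyset$. Otherwise take a sample for $\mu/m$. A vertex of $X(\mu)$ is adjacent to at least $3s/(4m)$ terms, and a vertex of $I$ to at most $s/(2m)$. So $h=\lceil3s/(4m)\rceil$ gives the required set.
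\end{proof}

\section{$S_{t,t,t}$-free graphs}\label{sec:alg}

In this section $G$ is $S_{t,t,t}$-free. With $\varepsilon$ and $a$ from Lemma~\ref{lem:sep}, put
\[
A=10(a+256),\qquad \Delta=4A,\qquad M_0=\max\{(24A)^2,\ 4800\Delta/\varepsilon\}.
\]
For $M\ge M_0$, a measure $\mu$ is \emph{$M$-admissible} if $|\mu|\le M$, $\lambda(\mu)\le6A/\sqrt M$, and every nonempty $Z\subseteq\supp\mu\sm I$ has a vertex $v$ with $\mu(N(v)\cap Z)\le2\Delta$. Any measure below an $M$-admissible one is $M$-admissible. An admissible $\mu$ has $\lambda(\mu)\le1/4$. Removing the vertices of $\supp\mu\sm I$ one at a time also shows that
\begin{equation}\label{sparse}
e(\mu)\le4\Delta|\mu|+2\lambda(\mu)|\mu|\le(4\Delta+1)|\mu|.
\end{equation}

Two measures are \emph{close} if they are comparable and their masses on $V\sm I$ differ by at most $256$. An \emph{$M$-position} is a pair $(\mu,C)$, where $\mu$ is $M$-admissible and $C$ is a component of $G\sm X(\mu)$. An \emph{$M$-escape} is a nonempty set $\cE$ of $M$-positions such that every $(\mu,C)\in\cE$ satisfies the following.
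\begin{itemize}\itemsep0pt
\item[(E1)] $|C|\ge2$.
\item[(E2)] For each $M$-admissible $\mu'$ close to $\mu$, there is $(\mu',C')\in\cE$ such that $C'$ meets $C$.
\item[(E3)] Every decomposition of $G[C]$ has a particle $P$ with this property: for each $M$-admissible $\mu'\ge\mu$ close to $\mu$, there is $(\mu',C')\in\cE$ such that $C'$ meets $P$.
\end{itemize}
In (E2) we have $C'\subseteq C$ if $\mu'\ge\mu$, and $C'\supseteq C$ if $\mu'\le\mu$. So, by moving from $\mu$ to $\mu'$ in small steps, we obtain:
\begin{equation}\label{move}
\longbox{In an $M$-escape, the conclusion of (E2) holds for every $M$-admissible $\mu'$ that is comparable with $\mu$.}
\end{equation}

\begin{lemma}\label{lem:esc}
There is no $M_0$-escape.
\end{lemma}
\begin{proof}
There is no $M$-escape with $M\ge n$. Indeed, by \eqref{move} we could move to the measure $0$ and then to $\one_I$; but $X(\one_I)=V\sm I$, which contradicts (E1). So it suffices to turn an $M$-escape $\cE$, where $M\ge M_0$, into a $4M$-escape.

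Put $q=\sqrt M$ and $U(\omega)=V\sm X(\omega/\Delta)$. An $(A,q)$-patch has mass at most $M/24$, and so does $\omega/\Delta$ if $|\omega|\le4M$. Let $\cE^+$ be the set of $4M$-positions $(\omega,C^+)$ for which there is $(\mu,C)\in\cE$ with
\[
C\subseteq C^+,\qquad |\mu|\le M/3,\qquad \mu\le\omega+\tau\ \text{ for some $(A,q)$-patch $\tau$ in $U(\omega)$.}
\]
We call $(\mu,C)$ a \emph{witness}. The set $\cE^+$ satisfies (E1), and taking $\omega=\mu=0$ shows that it is nonempty.

In the next two claims, $\omega$ and $\omega'$ are close $4M$-admissible measures, $\omega^*$ is the larger of them, and $\tau$ is a $(2A,q)$-patch in $U(\omega)$.
\begin{equation}\label{adm}
\longbox{If $\tau'$ is an $(A,q)$-patch in $U(\omega')$, then every measure $\sigma\le\omega^*+\tau+\tau'$ of mass at most $M$ is $M$-admissible.}
\end{equation}
Proof: We have $\lambda(\sigma)\le6A/\sqrt{4M}+3A/q=6A/\sqrt M$. Let $Z\subseteq\supp\sigma\sm I$ be nonempty. If $Z$ avoids the support of $\tau+\tau'$, use the admissibility of $\omega^*$. Otherwise $Z$ has a vertex $v\in U(\omega)\cup U(\omega')$, and $\sigma(N(v)\cap Z)\le\Delta+256+3A\le2\Delta$. This proves \eqref{adm}.

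\begin{equation}\label{rebuild}
\longbox{Let $(\mu,C)\in\cE$, where $|\mu|\le M/2$ and $\mu\le\omega+\tau$. Then there is $(\omega',C^+)\in\cE^+$ such that $C^+$ meets $C$.}
\end{equation}
Proof: Put $\hat\omega=\min(\omega',1)$, so that $X(\hat\omega)=X(\omega')$, and put $\mu_0=\max(\mu,\omega'/\Delta)$. We construct measures $0=\tau_0\le\tau_1\le\cdots$ and sets $C\supseteq C_0\supseteq C_1\supseteq\cdots$ such that:
\begin{itemize}\itemsep0pt
\item $\tau_i$ is an $(iA/10,q)$-patch in $U(\omega')$, and $(\mu_0+\tau_i,C_i)\in\cE$;
\item the component $D_i$ of $G\sm X(\omega'/\Delta+\tau_i)$ that contains $C_i$ satisfies $m_i:=\hat\omega(N[D_i])\le(3/4)^i\cdot4M$.
\end{itemize}
We stop as soon as $m_i\le M/4$, which happens for some $i\le10$. Hence all the measures to which we move are $M$-admissible, by \eqref{adm}. The set $C_0$ is given by \eqref{move}.

Suppose that $m_i>M/4$. Let $V_0=\{v\mid\hat\omega(N[v])\le\varepsilon M/5\}$. Since $\Delta+1\le\varepsilon M/5$, we have $D_i\subseteq U(\omega')\subseteq V_0$. By \eqref{sparse}, $\sum_v\hat\omega(v)\hat\omega(N[v])\le20\Delta M$, so
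\[
\hat\omega(V\sm V_0)\le100\Delta/\varepsilon\le M/48.
\]
The restriction of $\hat\omega$ to $N[D_i]\cap V_0$ therefore has mass between $M/5$ and $m_i$. Normalize it to a probability measure $\nu$. Lemma~\ref{lem:sep} applies to $\nu$ and $U=D_i$, and gives an $(a,q)$-patch $\sigma$ in $D_i$.

By \eqref{move} there is $(\mu_0+\tau_i+\sigma,\tilde C)\in\cE$ with $\tilde C\subseteq C_i$. Let $\tilde D$ be the component of $G\sm X(\omega'/\Delta+\tau_i+\sigma)$ that contains $\tilde C$. Then $\tilde D\subseteq D_i\sm X(\sigma)$, so $G[\tilde D]$ has a decomposition as in Lemma~\ref{lem:sep}. Let $P\cap\tilde C$ be the particle that (E3) provides for its restriction to $\tilde C$. We have $P\subseteq W(Y)$ with $|Y|\le2$, and Lemma~\ref{lem:seal} gives a $(256,q)$-patch $\sigma'$ in $\tilde D$ such that $X(\sigma')$ seals the nodes of $Y$.

Put $\tau_{i+1}=\tau_i+\sigma+\sigma'$. By (E3) there is $(\mu_0+\tau_{i+1},C_{i+1})\in\cE$ such that $C_{i+1}$ meets $P\cap\tilde C$. Then $D_{i+1}$ is a subset of $\tilde D\sm X(\sigma')$ that meets $P$, so it lies in a particle by Lemma~\ref{lem:seal}. Hence $m_{i+1}\le\frac23m_i+M/48\le\frac34m_i$, which completes the step.

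Once $m_i\le M/4$, put
\[
\rho=\max(\omega'/\Delta,\ \hat\omega\one_{N[D_i]}),\qquad \mu'=\rho+\tau_i.
\]
Then $\mu'\le\omega'+\tau_i$ and $|\mu'|\le M/24+M/4+M/24=M/3$. Using \eqref{move}, move up from $\mu_0+\tau_i$ to $\max(\mu,\rho)+\tau_i$, and then down to $\mu'$. We reach $(\mu',C')\in\cE$ such that $C'$ meets $C_i$. As $\mu'\ge\omega'/\Delta+\tau_i$, we have $C'\subseteq D_i$. So every $v\in C'$ has $N(v)\subseteq N[D_i]$, and hence $\hat\omega(N(v))\le\mu'(N(v))<1$. Thus $C'$ lies in a component $C^+$ of $G\sm X(\omega')$, and $(\mu',C')$ is a witness for $(\omega',C^+)$. This proves \eqref{rebuild}.

\medskip

Now let $(\omega,C^+)\in\cE^+$ have witness $(\mu,C)$. Property (E2) follows from \eqref{rebuild}. For (E3), take a decomposition of $G[C^+]$, restrict it to $C$, and let $P$ be the particle that (E3) provides in $\cE$. As above, take a $(256,q)$-patch $\sigma$ in $C$ that seals the nodes of a set $Y$ with $P\subseteq W(Y)$. Since $C\subseteq U(\omega)$, the measure $\mu+\sigma$ is $M$-admissible by \eqref{adm}. So there is $(\mu+\sigma,\tilde C)\in\cE$ such that $\tilde C$ meets $P$. By Lemma~\ref{lem:seal}, $\tilde C$ lies in a particle $P^+$ of the decomposition of $G[C^+]$. For every $4M$-admissible $\omega'\ge\omega$ close to $\omega$, Claim~\eqref{rebuild} applies to $(\mu+\sigma,\tilde C)$ and gives a position of $\cE^+$ with measure $\omega'$ whose component meets $P^+$. Hence $\cE^+$ is a $4M$-escape.
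\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:vc} for $F=S_{t,t,t}$.}
Replace the weight $w(v_i)$ of the $i$-th vertex by $2^{n+1}w(v_i)+2^i$. There is now a unique heaviest stable set. It is maximal, it is optimal for the original weights, and we take it as $I$.

Let $\cX$ be given by Lemma~\ref{lem:sample} for $M_0$. Put $k=12(3t+13)+1$, and let $\cX^*$ consist of the unions of at most $2k+1$ members of $\cX$. For each component $K$ of a graph $G\sm X$ with $X\in\cX$, and each $Z\subseteq K$ of size $k$, apply Theorem~\ref{thm:BMNP} to $G[K]$ with weights $\one_Z$. Denote the resulting set and decomposition by $S(K,Z)$ and $\mathcal H(K,Z)$.

For each $X\in\cX^*$ the algorithm keeps a stable set $J_X$ of $G\sm X$, initially the set of isolated vertices of $G\sm X$. It performs $n|\cX^*|+1$ rounds. In a round, let $\cJ$ be the list of all sets $J_X$ at its start. For each $X\in\cX^*$ and each component $D$ of $G\sm X$, replace $J_X\cap D$ by the heaviest of the following sets:
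\begin{itemize}\itemsep0pt
\item[(I)] the sets $J\cap D$ with $J\in\cJ$;
\item[(II)] for each pair $(K,Z)$ with $D\subseteq K\sm N[S(K,Z)]$, the output of Lemma~\ref{lem:match} for the restriction of $\mathcal H(K,Z)$ to $D$ and the sets in (I).
\end{itemize}
At the end it returns the heaviest set $J_X$. The running time is $n^{O(d+1)}$, and we must show that the output is $I$.

Call $X\in\cX^*$ \emph{safe} if it is disjoint from $I$. If $X$ is safe and $D$ is a component of $G\sm X$, then $I\cap D$ is the unique heaviest stable set of $G[D]$. So the equality $J_X\cap D=I\cap D$, once true, remains true. There are at most $n|\cX^*|$ such pairs $(X,D)$, so in some round the equality becomes true for no new pair. Fix this round and its list $\cJ$.

A set $Q\subseteq V$ is \emph{known} if $J\cap Q=I\cap Q$ for some $J\in\cJ$, and \emph{unknown} otherwise. Supersets of unknown sets are unknown. Our aim is to show that $V$ is known.
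\begin{equation}\label{known}
\longbox{Let $X$ be safe. Then every unknown set meets an unknown component of $G\sm X$. If $D$ is an unknown component of $G\sm X$, then every decomposition of $G[D]$ used in (II) has an unknown particle.}
\end{equation}
Proof: By (I), $J_X$ agrees with $I$ on every known component of $G\sm X$ at the end of the round, and hence at its start. It also agrees with $I$ on $X$. This gives the first statement. If all particles of a decomposition in (II) are known, then by Lemma~\ref{lem:match} $J_X$ agrees with $I$ on $D$ at the end of the round, and hence at its start. This proves \eqref{known}.

\medskip

The second statement extends to decompositions that the algorithm never sees.
\begin{equation}\label{hidden}
\longbox{Let $X\in\cX$ be safe, and let $K$ be an unknown component of $G\sm X$. Then every decomposition of $G[K]$ has an unknown particle.}
\end{equation}
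Proof: Suppose that all particles of a decomposition $(H,\eta)$ of $G[K]$ are known. Nodes, rungs and the sets $W(Y)$ will refer to this decomposition. By Lemma~\ref{lem:seal} with $q=512$, and Lemma~\ref{lem:sample}, each node $y$ is sealed by a safe set $X_y\in\cX$.

For a set $Y$ of at most $2k$ nodes, a \emph{$Y$-piece} is an unknown component of $G\sm(X\cup\bigcup_{y\in Y}X_y)$ contained in $K$. Thus $K$ is a $\emptyset$-piece. If $Y\subseteq Y'$, then every $Y'$-piece lies in a $Y$-piece, and by \eqref{known} every unknown subset of a $Y$-piece $D$ meets a $Y'$-piece contained in $D$.

A $Y$-piece lies in no particle. By Lemmas~\ref{lem:conn} and~\ref{lem:seal}, it avoids $W(Y)$, it has active nodes, and these all lie in one component of $H^\circ\sm Y$, which we call its \emph{home}. Among all $Y$-pieces with $|Y|\le k$, choose one, $D$, whose home $R$ has the fewest nodes, and fix its set $Y$. This choice has the following consequence.
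\begin{itemize}
\item[($*$)] If $Y'\supseteq Y$ and $D'\subseteq D$ is a $Y'$-piece with home $R'$, then at least $k$ nodes outside $R'$ have a neighbor in $R'$ in $H^\circ$.
\end{itemize}
Indeed, $R'\subseteq R$. Let $Y''\subseteq Y'$ be the set of these nodes. The $Y''$-piece that contains $D'$ has home $R'$. For $y\in R'$ it contains a $(Y''\cup\{y\})$-piece, whose home is smaller than $R$. So $|Y''|+1>k$.

Consider the edges of $H^\circ$ between $Y$ and $R$. If fewer than $k$ nodes covered them, then adding these nodes to $Y$ would contradict ($*$), because all neighbors of the new home would lie in the cover. By K\H{o}nig's theorem, $k$ of these edges form a matching, and it covers $Y$. Fix a rung for every edge of $H^\circ$, and form $Z$ by taking one vertex from the rung of each edge of the matching.

Let $S=S(K,Z)$, and let $Y_0$ be the set of nodes that index the atoms meeting $S$. A $(Y\cup Y_0)$-piece $D'\subseteq D$ avoids $W(Y_0)$, and hence $N[S]$. By \eqref{known}, $P\cap D'$ is unknown for some particle $P$ of $\mathcal H(K,Z)$. Let $Y_1\supseteq Y_0$ be the set of nodes that index the atoms meeting $S_P$. Then $|Y_1|\le3(3t+13)<k/4$ and $N[S_P]\cap K\subseteq W(Y_1)$. Take a $(Y\cup Y_1)$-piece $D''\subseteq D'$ that meets $P$, and let $R_1$ be the component of $H^\circ\sm Y_1$ that contains its home.

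Rungs of edges with a common end touch, and $D''$ touches every rung at each of its active nodes. So the union of $D''$ and the rungs of the edges of $R_1$ is connected. It meets $P$ and avoids $W(Y_1)$, so it is contained in $P$. Since $|P\cap Z|\le k/2$, at most $k/2$ edges of the matching lie in $R_1$. Each node of $Y\cap R_1$ is matched to a node of $R_1\cup Y_1$, and therefore $|Y\cap R_1|\le k/2+|Y_1|$. But all neighbors of the home of $D''$ lie in $(Y\cap R_1)\cup Y_1$, which has fewer than $k$ nodes. This contradicts ($*$) and proves \eqref{hidden}.

\medskip

Suppose that $V$ is unknown, and let $\cE$ be the set of $M_0$-positions $(\mu,C)$ with $C$ unknown. For each $M_0$-admissible $\mu$, choose a safe $X_\mu\in\cX$ containing $X(\mu)$. Every component of $G\sm X_\mu$ lies in a component of $G\sm X(\mu)$. So by \eqref{known} every unknown set meets an unknown component of $G\sm X(\mu)$. It follows that $\cE$ is nonempty and satisfies (E2).

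Let $(\mu,C)\in\cE$. By \eqref{known}, $C$ contains an unknown component $K$ of $G\sm X_\mu$. Restricting to $K$ and using \eqref{hidden}, we see that every decomposition of $G[C]$ has an unknown particle, and this particle satisfies (E3).

Finally, suppose that $C=\{v\}$. Then $v$ has no neighbor in $I$, so $v\in I$, and $v$ is an isolated vertex of $G\sm X_\mu$. Thus $v\in J_{X_\mu}$ at all times, and $C$ is known. Hence (E1) holds too.

So $\cE$ is an $M_0$-escape, contrary to Lemma~\ref{lem:esc}. We conclude that $V$ is known. This means that some $J_X$ equals $I$, and the algorithm returns it. \hfill$\Box$

\section{$F$-free graphs and ($F$, bull)-free graphs}\label{sec:bull}

\noindent{\bf Proof of Theorem~\ref{thm:vc}.}
Choose $t,\ell\ge2$ such that $F$ is an induced subgraph of the disjoint union of $\ell$ copies of $S_{t,t,t}$. Let $G$ be $F$-free, and let $I$ be a maximal stable set of maximum weight. Among any $\ell$ induced copies of $S_{t,t,t}$ in $G$, two touch. Put $b=4\ell^2(3t+1)^2$. Lemma~\ref{lem:pack} with $q=4b$ gives a measure $\tau$ such that $|\tau|\le4b^2$, $\lambda(\tau)\le1/4$, and $G\sm X(\tau)$ is $S_{t,t,t}$-free.

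Construct $\cX$ by Lemma~\ref{lem:sample} with $M=4b^2$. For each $X\in\cX$ such that $G\sm X$ is $S_{t,t,t}$-free, run the algorithm of Section~\ref{sec:alg} on $G\sm X$, whose VC-dimension is at most $d$. One of these graphs contains $I$, so the heaviest output is optimal. \hfill$\Box$

\medskip

For the remaining results we use three known theorems. A graph is \emph{prime} if, for every set $Z$ with $1<|Z|<n$, some vertex outside $Z$ has both a neighbor and a non-neighbor in $Z$. A class is \emph{hereditary} if it is closed under taking induced subgraphs. A graph is \emph{split} if its vertex set is the union of a clique and a stable set.

\begin{theorem}[\cite{LM}]\label{thm:LM}
If MWSS is polynomial on the prime graphs of a hereditary class, then it is polynomial on the whole class.
\end{theorem}

\begin{theorem}[\cite{RS}; see {\cite[Lemma 2.4]{MP}}]\label{thm:wheel}
If $G$ is prime and bull-free and $v\in V$, then $G\sm N[v]$ is $\overline{C_8}$-free.
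\end{theorem}

\begin{theorem}[\cite{BLLPT,L}]\label{thm:three}
A hereditary class has bounded VC-dimension if it omits some bipartite graph, the complement of some bipartite graph, and some split graph.
\end{theorem}

\noindent{\bf Proof of Theorem~\ref{thm:bull}.}
We begin as in \cite{MP}. By Theorem~\ref{thm:LM} we may take $G$ prime, and it is enough to solve MWSS in $G\sm N[v]$ for each vertex $v$. These graphs exclude the bipartite graph $F$ and the bull, which is split. By Theorem~\ref{thm:wheel} they also exclude $\overline{C_8}$. By Theorem~\ref{thm:three} their VC-dimension is bounded in terms of $F$, and Theorem~\ref{thm:vc} applies. \hfill$\Box$

\medskip

\noindent{\bf Proof of Corollary~\ref{cor}.}
The graph $F$ is bipartite, while $K_r$ is split and has a bipartite complement. So $(F,K_r)$-free graphs have bounded VC-dimension. Moreover, every graph has VC-dimension at most $\log_2n$. Both statements now follow from Theorem~\ref{thm:vc}. \hfill$\Box$

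\section{Concluding remarks}

Our exponents are very large. For $P_7$ and $S_{1,2,3}$, the algorithms of Maffray and Pastor \cite{MP} remain much faster.

We were not able to remove $d$ from the exponent in Theorem~\ref{thm:vc}, and so the existence of a polynomial algorithm for $F$-free graphs, with $F$ special, remains open. Lemma~\ref{lem:esc} holds in all $S_{t,t,t}$-free graphs, and the only loss is the size of the family in Lemma~\ref{lem:sample}. It would be interesting to know whether a polynomial family of sets can always replace it in the algorithm.

{\small
\begin{thebibliography}{99}\itemsep0pt
\bibitem{ACDPR} T.~Abrishami, M.~Chudnovsky, C.~Dibek, M.~Pilipczuk, P.~Rz\k{a}\.zewski. Max Weight Independent Set in sparse graphs with no long claws. arXiv:2309.16995.
\bibitem{A} V.E.~Alekseev. On the local restrictions effect on the complexity of finding the graph independence number. \emph{Combinatorial-Algebraic Methods in Applied Mathematics} (1983), 3--13 (in Russian).
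\bibitem{BMNP} R.~Bourneuf, J.~Masa\v{r}\'ikov\'a, W.~Nadara, M.~Pilipczuk. Graphs with no long claws: an improved bound for the analog of the Gy\'arf\'as' path argument. MFCS 2025; arXiv:2501.13907.
\bibitem{BLLPT} N.~Bousquet, A.~Lagoutte, Z.~Li, A.~Parreau, S.~Thomass\'e. Identifying codes in hereditary classes of graphs and VC-dimension. \emph{SIAM J. Discrete Math.} 29 (2015).
\bibitem{BLT} N.~Bousquet, A.~Lagoutte, S.~Thomass\'e. Clique versus independent set. \emph{European J. Combin.} 40 (2014).
\bibitem{BM} A.~Brandst\"adt, R.~Mosca. Maximum weight independent sets for ($P_7$, triangle)-free graphs in polynomial time. \emph{Discrete Appl. Math.} 236 (2018).
\bibitem{CCKPR} M.~Chudnovsky, J.~Czy\.zewska, K.~Kluk, M.~Pilipczuk, P.~Rz\k{a}\.zewski. Sparse induced subgraphs in $P_7$-free graphs of bounded clique number. ISAAC 2025.
\bibitem{CPPT} M.~Chudnovsky, M.~Pilipczuk, M.~Pilipczuk, S.~Thomass\'e. Quasi-polynomial time approximation schemes for the Maximum Weight Independent Set problem in $H$-free graphs. \emph{SIAM J. Comput.} 53 (2024).
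\bibitem{CR} M.~Chudnovsky, P.~Rz\k{a}\.zewski. Max Weight Independent Set in graphs with no long claws nor large induced bicliques. arXiv:2611.00411.
\bibitem{CS} M.~Chudnovsky, P.~Seymour. The three-in-a-tree problem. \emph{Combinatorica} 30 (2010).
\bibitem{GL} P.~Gartland, D.~Lokshtanov. Independent set on $P_k$-free graphs in quasi-polynomial time. FOCS 2020.
\bibitem{GLMPPR} P.~Gartland, D.~Lokshtanov, T.~Masa\v{r}\'ik, M.~Pilipczuk, M.~Pilipczuk, P.~Rz\k{a}\.zewski. Maximum weight independent set in graphs with no long claws in quasi-polynomial time. STOC 2024.
\bibitem{GKPP} A.~Grzesik, T.~Klimo\v{s}ov\'a, M.~Pilipczuk, M.~Pilipczuk. Polynomial-time algorithm for maximum weight independent set on $P_6$-free graphs. \emph{ACM Trans. Algorithms} 18 (2022).
\bibitem{HS} S.~Hajebi, S.~Spirkl. Preprint, arXiv:2605.01223, Lemma 6.2 (as quoted in \cite{CR}).
\bibitem{LLS} Y.~Li, P.M.~Long, A.~Srinivasan. Improved bounds on the sample complexity of learning. \emph{J. Comput. System Sci.} 62 (2001).
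\bibitem{L} V.~Lozin. Graph parameters, Ramsey theory and the speed of hereditary properties. arXiv:1608.07727.
\bibitem{LM} V.~Lozin, M.~Milani\v{c}. A polynomial algorithm to find an independent set of maximum weight in a fork-free graph. \emph{J. Discrete Algorithms} 6 (2008).
\bibitem{MP} F.~Maffray, L.~Pastor. Maximum Weight Stable Set in ($P_7$, bull)-free graphs and ($S_{1,2,3}$, bull)-free graphs. arXiv:1611.09663.
\bibitem{PPR} M.~Pilipczuk, M.~Pilipczuk, P.~Rz\k{a}\.zewski. Quasi-polynomial-time algorithm for independent set in $P_t$-free graphs via shrinking the space of induced paths. SOSA 2021.
\bibitem{RS} B.~Reed, N.~Sbihi. Recognizing bull-free perfect graphs. \emph{Graphs Combin.} 11 (1995).
\bibitem{ST} P.~Seymour, R.~Thomas. Graph searching and a min-max theorem for tree-width. \emph{J. Combin. Theory Ser. B} 58 (1993).
\bibitem{VC} V.N.~Vapnik, A.Ya.~Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. \emph{Theory Probab. Appl.} 16 (1971).
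\end{thebibliography}}

\end{document}
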